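# Pfister's conjecture on the u-invariant of real function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ have transcendence degree $d$ over $\mathbb R$. We prove that a quadratic form over $K$ in more than $2^d$ variables is isotropic if its signature is zero at every ordering of $K$. This is Pfister's conjecture $u(K)\le 2^d$. For formally real fields it was known only for $d\le 2$.

## 1. Introduction

An and Đoković [AD] call a subspace of a representation of a compact group *universal* if it meets every orbit. They prove universality from a nonzero Euler class, and end by asking whether an obstruction class is always the reason for it.

A basic instance is the space of $r$-tuples of symmetric $N\times N$ matrices, with the subspace where all $(1,1)$ entries vanish. An orbit meets this subspace exactly when the $r$ quadratic forms have a nontrivial common zero. For $U(N)$ the Euler class over $\mathbb{CP}^{N-1}$ is nonzero when $N>r$. This gives the Tsen–Lang theorem that quadratic forms in more than $2^d$ variables over a complex function field of dimension $d$ are isotropic. For $SO(N)$ the bundle over $\mathbb{RP}^{N-1}$ is trivial, and one needs another way to decide which orbits meet the subspace. Pfister's conjecture, the real counterpart of the Tsen–Lang theorem, is a problem of this kind.

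The Elman–Lam invariant $u(K)$ is the supremum of the dimensions of anisotropic forms over $K$ that are torsion in the Witt group. For formally real $K$, torsion means signature zero at all orderings. For nonreal $K$, every form is torsion [Lam].

**Theorem 1.** *If $K$ has transcendence degree $d$ over $\mathbb R$, then $u(K)\le 2^d$. Equality holds if $K$ is finitely generated and $d\ge1$. In particular, $u(\mathbb R(x_1,\dots,x_d))=2^d$ for $d\ge 1$.*

**Previous results.** Pfister conjectured this bound in 1982 [Pf, Conjecture 2]; see also [Lam, XIII, Question 6.5].

- The case $d=1$ is due to Witt, and $d=2$ to Benoist [Ben].
- The nonreal case follows from Beraldo's recent proof of Lang's $C_d$ conjecture [Ber]. Formally real fields are not $C_d$ for any $d$.
- For formally real $K$ and $d\ge3$, the best bounds I know have the form $2^{d+2}-O(d)$ (Elman–Lam, Becher [Bec]).

The new part of Theorem 1 is thus the formally real case for all $d\ge3$. The proof uses neither [Ben] nor [Ber]. Pfister also stated the conjecture over arbitrary real closed fields, and I do not prove it over non-archimedean ones.

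**Method.** We fibre a model of $K$ by a pencil with parameter $t$. Searching for an isotropic vector of large degree on the fibres gives $r$ quadrics in $N>2r$ variables over $\mathbb R(t)$. We choose the search space so that few linear combinations of these quadrics have low rank (§§3–4), and all combinations have small signature relative to their rank (§5). The complex solution varieties are then rationally connected, and their real smooth loci are nonempty and connected (§§2, 6). We conclude with the following case of Wu's approximation theorem [Wu]. Since that result is very recent, §7 includes a proof.

**Theorem 2.** *Let $f:\mathfrak X\to\mathbb P^1_{\mathbb R}$ be a morphism from a smooth projective real variety, with rationally connected general complex fibre. Every $C^\infty$ section of $\mathfrak X(\mathbb R)\to\mathbb P^1(\mathbb R)$ is a uniform limit of algebraic sections.*

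Section 2 adapts Agrachev's duality for quadratic maps [Ag] and the geometric circle method [BS]. Applying the circle method to jet schemes is an idea of Glas and Hase-Liu [GH]. The compressions in §3 are standard in additive combinatorics.

## 2. Zeros of quadratic maps

Let $Q:U\to S$ be a polynomial map of degree at most 2 from an affine space of dimension $N$ to a vector space of dimension $r\ge1$. Put $Z=Q^{-1}(0)$, and let $Z^\circ\subset Z$ be the set where $dQ$ is onto.

Call $\theta\in S^*$ *critical* if $\theta Q$ has a critical point. Its rank $\rho(\theta)$ and, over $\mathbb R$, its positive index $p(\theta)$ are those of the quadratic part of $\theta Q$. Cohomology has coefficients in $\mathbb F_2$.

**Lemma 2.1.** *Over $\mathbb R$, suppose that for each $p$ the nonzero critical $\theta$ with $p(\theta)=p$ form a set of dimension $<p$. Then $H_c^{N-r}(Z)=\mathbb F_2$, and $H^k_c(Z)=0$ for $k>N-r$.*

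*Proof.* Let $\Gamma=\{(\theta,u):\theta Q(u)\le0\}$. Its fibre over $u\notin Z$ is a closed half-space, which has $H_c^*=0$. Hence $H_c^k(\Gamma)=H_c^{k-r}(Z)$.

Now project to $\theta$. If $\theta$ is not critical, the fibre is homeomorphic to a closed half-space. Otherwise it is
$$\{(x,y,z):|x|^2-|y|^2+c\le0\},\qquad x\in\mathbb R^{p(\theta)}.$$
Forgetting $x$ is a proper map whose nonempty fibres are balls. Its image is $\mathbb R^{N-p(\theta)}$ if $c\le0$, and has $H_c^*=0$ if $c>0$. So the fibre has cohomology only in degree $N-p(\theta)$.

The Leray spectral sequence gives $H_c^k(\Gamma\cap\{\theta\ne0\})=0$ for $k\ge N$. Thus $H_c^k(\Gamma)=H^k_c(U)$ for $k\geq N$. ∎

Now work over $\mathbb C$. For an affine subspace $L\subset U$ put
$$\Theta(L)=\{\theta:\theta Q\text{ is constant on }L\}.$$
Every $\theta\in\Theta(L)$ has rank at most $2\operatorname{codim}L$.

**Lemma 2.2.** *Fix $L$ and a polynomial $C$ of degree at most 2 on $L$. Let $T$ be the set of $\theta$ for which the critical set $L_\theta$ of $(\theta Q+C)|_L$ is nonempty and has a given dimension. Then $\dim T\le\max_{\theta\in T}\dim\Theta(L_\theta)$.*

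*Proof.* Take a path $\theta(s)$ through a smooth point $\theta$ of $T$. Any $u,v\in L_\theta$ extend to paths in $L_{\theta(s)}$, along which $\theta(s)Q+C$ takes equal values. Differentiating gives $\theta'(0)Q(u)=\theta'(0)Q(v)$. ∎

Fix $0<\kappa<1/2$. Call $L$ *good* if $\dim\Theta(L)\le\kappa\operatorname{codim}L$. A subspace of a direct sum $\bigoplus U_l$ is *split* if it has the form $\bigoplus W_l$ with $W_l\subset U_l$.

**Proposition 2.3.**

*(a) Suppose that all nonempty subspaces*
$$L_0=\operatorname{Crit}(\theta_0Q),\qquad L_1=\operatorname{Crit}(\theta_1Q|_{L_0})$$
*are good. Then $Z$ is an integral complete intersection, and $Z\setminus Z^\circ$ has codimension at least 2. If also $Q$ is real and $p(\theta)>\kappa\rho(\theta)$ for all real critical $\theta$ of positive rank, then $Z^\circ(\mathbb R)$ is nonempty and connected.*

*(b) Suppose that $U=\bigoplus U_l$, that $Q(u)=\sum Q_l(u_l)$ is homogeneous quadratic, and that all split subspaces are good. Then the first hypothesis of (a) holds, and $\mathbb P(Z)$ is rationally connected with canonical singularities.*

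*Proof.* The jet scheme $Z_e$ is defined by $Q(u(s))\equiv0\bmod s^{e+1}$. A linear combination of its equations is the coefficient of $s^e$ in $\theta(s)Q(u(s))$, where $\theta(s)=\sum_{a\le e}\theta_as^a$. We claim that the critical combinations of rank $\rho$ form a set of dimension at most $\kappa\rho$. This is claimed for $e\le1$ in (a), and for all $e$ in (b).

In (a), a critical pair $(\theta_0,\theta_1)$ has $L_0,L_1\neq\emptyset$, and its rank is $\operatorname{codim}L_0+\operatorname{codim}L_1$. Apply Lemma 2.2 first to $\theta_0$ and then to $\theta_1$.

In (b), let $B(s)$ be the symmetric matrix of $\theta(s)Q$. Put $W_{-1}=U$ and
$$W_a=\{u(0):B(s)u(s)\equiv0\bmod s^{a+1}\}.$$
These subspaces are split. Diagonalizing $B(s)$ over $\mathbb C[[s]]$ shows that the rank of the combination is $\sum_{a=0}^e\operatorname{codim}W_a$. By successive Schur complements, $W_a$ is the kernel of $\theta_aQ+C_a$ on $W_{a-1}$, where the form $C_a$ depends only on $\theta_0,\dots,\theta_{a-1}$. Apply Lemma 2.2 to each $\theta_a$ in turn. This proves the claim.

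The real part of a complex form of rank $\rho$ has positive index $\rho$. Since $2\kappa<1$, Lemma 2.1 applies to $Z_e$ viewed over $\mathbb R$. (In rank zero the critical combinations form a cone of dimension zero, so none is nonzero.) Thus $Z_e$ has dimension $(e+1)(N-r)$ and exactly one component of that dimension. No component can be smaller, so $Z_e$ is irreducible.

The fibres of $Z_1\to Z$ over $Z\setminus Z^\circ$ have dimension greater than $N-r$. Irreducibility of $Z_1$ therefore forces $\dim(Z\setminus Z^\circ)\le N-r-2$. In particular the complete intersection $Z$ is reduced.

Under the real hypothesis, Lemma 2.1 also applies to $Z(\mathbb R)$. Hence
$$H_c^{N-r}(Z^\circ(\mathbb R))=H_c^{N-r}(Z(\mathbb R))=\mathbb F_2.$$
As $Z^\circ(\mathbb R)$ is a manifold of dimension $N-r$, this proves (a).

In (b) all jet schemes are irreducible. For a local complete intersection this is equivalent to having canonical singularities [Mu]. Goodness of the subspace $0$ gives $N>2r$. So $\mathbb P(Z)$ is a Fano variety with canonical singularities, and such varieties are rationally connected [Zh]. ∎

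## 3. Monomial lattices

Let $q=\langle a_1,\dots,a_n\rangle$ be a torsion form over $K$ with $n>2^d$, and let $b$ be its bilinear form. The form is already defined and torsion over a finitely generated subfield, so assume $K$ finitely generated. The case $d=0$ is clear, and the case $\sqrt{-1}\in K$ is the Tsen–Lang theorem.

We may thus write $K=\mathbb R(X)$, with $X$ smooth, projective and geometrically integral of dimension $d\ge1$. By resolution, the divisors of the $a_l$ are supported on a strict normal crossings divisor $\bigcup_{k\in J}D_k$. Put $\alpha_l=(\operatorname{ord}_{D_k}a_l)_k\in\mathbb Z^J$.

For $I\subset J$, the *stratum* $X_I$ consists of the points lying on $D_k$ exactly for $k\in I$. A superscript $I$ denotes projection to $\mathbb Z^I$. The *$I$-classes* of indices are defined by the relation $\alpha_l^I\equiv\alpha_{l'}^I\bmod2$.

An *up-set* is a set stable under adding vectors with nonnegative even entries. A *lattice system* is a family of nonempty up-sets
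$$A_l\subset(\alpha_l+2\mathbb Z^J)\cap\mathbb N^J$$
such that, for every $I$, the set $A_l^I$ depends only on the $I$-class of $l$. The full sets $(\alpha_l+2\mathbb Z^J)\cap\mathbb N^J$ form one. Define fractional ideals
$$\mathcal E_l=\sum_{\gamma\in A_l}\mathcal O_X\Big(-\sum_k\tfrac12(\gamma_k-\alpha_{l,k})D_k\Big),\qquad \mathcal P=\sum_l a_l\mathcal E_l^2,$$
and put $\mathcal E=\bigoplus\mathcal E_l$. Then $b(\mathcal E,\mathcal E)=\mathcal P$.

Let $x\in X_I$ be any scheme point, and let $z_k$ be local equations of the $D_k$ for $k\in I$. Write $a_l=c_lz^{\alpha_l^I}$ with $c_l$ a unit. After formal multiplication by $z^{\alpha_l^I/2}$, the module $\mathcal E_{l,x}$ is generated by the monomials $z^{\gamma/2}$ with $\gamma\in A^I_l$, and $q=\sum c_lf_l^2$. The monomials of $\mathcal P_x$ have exponent set $B(A^I)$, where
$$B(A)=\bigcup_l\tfrac12(A_l+A_l).$$

The torsion hypothesis enters only through the following fact.

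**(T)** *For every $I$-class $\chi$, the form $\langle c_l(x):l\in\chi\rangle$ is torsion over the residue field of $x$.*

To see this, complete the $z_k$ to a regular system of parameters and take the associated lexicographic valuation. The forms in (T) are residue forms of $q$, and residue maps on Witt groups are additive.

A family $A=(A_l)$ of up-sets is *$\kappa$-balanced* if all cofinite subsets $A'_l\subset A_l$ satisfy
$$|B(A)\setminus B(A')|\le\kappa\sum_l|A_l\setminus A_l'|.\tag{1}$$

**Lemma 3.1.** *It suffices to check (1) when the $A'_l$ are up-sets. If $(A_l)$ is $\kappa$-balanced, then $(A_l\times2\mathbb N)$ is $2\kappa$-balanced.*

*Proof.* Cofinite sets $E,F\subset\mathbb N$ satisfy
$$|\mathbb N\setminus(E+F)|\le|\mathbb N\setminus E|+|\mathbb N\setminus F|.$$
This follows from $|E_0+F_0|\ge|E_0|+|F_0|-1$, applied to long initial segments.

Fix a coordinate direction. On each line in that direction, move the points of $A_l\setminus A_l'$ to the beginning of the half-line cut out by $A_l$. This preserves the right side of (1). By the displayed inequality, applied to each pair of lines, it does not decrease the left side. Each effective move lowers the sum of the coordinates of the missing points. So repeating in all directions ends with up-sets.

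For up-sets $A_l'\subset A_l\times2\mathbb N$, the slices $A'(s)$ at height $2s$ increase with $s$. The slices of $B(A')$ at heights $2s$ and $2s+1$ therefore both contain $B(A'(s))$. Sum (1) over $s$. ∎

Because $n>2^d$, we can fix numbers
$$\kappa_{-1}=0,\qquad\kappa_0=\frac1n,\qquad \kappa_j>2\kappa_{j-1},\qquad\kappa:=\kappa_{d-1}<\frac12 .$$
A lattice system is *balanced up to $j$* if $A^I$ is $\kappa_{|I|}$-balanced whenever $|I|\le j$ and $X_I\ne\emptyset$. Every lattice system is balanced up to $0$.

A *monomial model of dimension $j$* consists of the modules over $\mathbb C[[z_1,\dots,z_j]]$ with exponent sets $A^I_l\times(2\mathbb N)^{j-|I|}$, with a form $\sum c_lf_l^2$ whose coefficients are units. Here $|I|\le j$ and $X_I\neq\emptyset$. We write $W^2$ for the linear span of $b(W,W)$.

**Lemma 3.2.** *Let $A$ be balanced up to $j$. Let $E$ be a finite product of monomial models of dimension $j$, with componentwise product $b$. If a split subspace $W\subset E$ contains all elements of sufficiently high order, then*
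$$\dim E^2/W^2\le\kappa_j\dim E/W.$$

*Proof.* Define the initial monomial of an element as the lowest monomial, in graded lexicographic order, of its first nonzero component. Both codimensions count missing initial monomials. Within one factor, initial monomials multiply. Now use Lemma 3.1 and $2^{j-|I|}\kappa_{|I|}\le\kappa_j$. ∎

## 4. The global inequality

Embed $X$ nondegenerately in $\mathbb P^\nu$, with homogeneous polynomial ring $\mathsf S$. Given a lattice system, put
$$M=\bigoplus_{m\ge0}H^0(\mathcal E(m+s_0)),\qquad P=M^2\subset\bigoplus_{m\ge0}H^0(\mathcal P(m+2s_0)).$$
Choose $s_0$ so large that $M$, and hence $P$, is generated in degree zero. Both modules are torsion-free on $X$, and $M$ is a direct sum over $l$. In this section we extend scalars to $\mathbb C$. "Bounded" always means independently of $m$.

**Lemma 4.1.** *Let $G$ be a finitely generated graded module, generated in degree zero, over a polynomial ring in at most $\nu+1$ variables. Let $W\subset G_m$. Then*
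$$\operatorname{codim}(\mathsf S_1W)\le\Big(1+\frac{\nu}{m+1}\Big)\operatorname{codim}W.\tag{2}$$
*For a general linear form $h$, let $W_a\subset(G/hG)_a$ be the image of $\{f\in G_a:h^{m-a}f\in W\}$. Then*
$$\sum_{a=0}^m\operatorname{codim}W_a=\operatorname{codim}W,\qquad \mathsf S_1W_a\subset W_{a+1}\quad(a<m).$$

*Proof.* For (2), pass to a free module and then to initial monomials. If a monomial lies outside $\mathsf S_1W$, all its divisors of degree $m$ lie outside $W$. Count these incidences, each weighted by the exponent of the removed variable. Each monomial of degree $m+1$ has total weight $m+1$. Each monomial of degree $m$ has total weight at most $m+\nu+1$.

The equality follows from the filtration of $G_m/W$ by the images of $h^{m-a}G_a$. For the inclusion, let $h^{m-a}f\in W$ and $x\in\mathsf S_1$. Since $h$ is general, $f$ extends to a path with $(h+sx)^{m-a}f(s)\in W$. Differentiating gives $h^{m-a-1}((m-a)xf+hf'(0))\in W$. ∎

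For a finite subscheme $\Gamma\subset\mathbb P^\nu$, we have $(\mathsf S/I_\Gamma)_m\cong\mathcal O_\Gamma$ once $m\geq\operatorname{length}\Gamma-1$. Using finite presentations, we get
$$(M/I_\Gamma M)_m\cong\mathcal E|_\Gamma,\qquad (P/I_\Gamma P)_m\cong\mathcal P|_\Gamma\tag{3}$$
for large $m$, uniformly over all $\Gamma$ of bounded length.

**Lemma 4.2.** *If $\theta\in P_{2m}^*$ has bounded rank on $M_m$ and $m$ is large, then $\theta$ factors through $\mathcal P|_\Gamma$ for some $\Gamma$ of bounded length.*

*Proof.* First let $\theta\in\mathsf S_{2m}^*$ have rank $\rho<m$ on $\mathsf S_m$. This case is known [BB], and we recall the argument. Let $H$ be the Hilbert function of $\mathsf S/\operatorname{Ann}\theta$. Macaulay's bound says that $H(a+1)\le H(a)$ when $H(a)\le a$. Together with $H(m-1)=H(m+1)$, it gives $H(m)=H(m+1)=\rho$. By Gotzmann's persistence theorem, $(\operatorname{Ann}\theta)_m$ generates the ideal of a scheme of length $\rho$ in degrees $\ge m$. (See [BH, §§4.2–4.3] for both theorems.) So $\theta$ vanishes on this ideal.

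In general, apply this to each functional $f\mapsto\theta(f\,b(e,e'))$, where $e,e'$ run over a basis of $M_0$. Take the union of the resulting schemes and use (3). ∎

A *$j$-section* is $X\cap\Lambda$, where $\Lambda$ is a linear subspace of codimension $d-j$. It is *transverse at $x$* if $\Lambda$ meets the stratum of $x$ transversally there. In that case the completion of $\mathcal E|_{X\cap\Lambda}$ at $x$ is a monomial model of dimension $j$. The section is *almost transverse* if it is transverse outside a finite set. Write $M^\Lambda=M/I_\Lambda M$ and $P^\Lambda=P/I_\Lambda P$.

**Proposition 4.3.** *Let $0\le j\le d-1$, and let $W\subset M^\Lambda_m$ be split, so that $W^2\subset P^\Lambda_{2m}$.*

*(a) If $A$ is balanced up to $j-1$ and $\kappa'>2\kappa_{j-1}$, then for almost transverse $j$-sections,*
$$\operatorname{codim}W^2\le\kappa'\operatorname{codim}W+C.$$

*(b) If $A$ is balanced up to $j$, then for transverse $j$-sections and $m\ge m_0$,*
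$$\operatorname{codim}W^2\le\kappa_j\operatorname{codim}W.$$

*The constants $C$ and $m_0$ do not depend on $\Lambda$, $m$ or $W$.*

*Proof.* Statement (b) holds for $j=-1$, where the sections are empty. Indeed the Zariski open sets $\{\Lambda:P^\Lambda_a=0\}$ increase with $a$ and cover the set of empty sections, so one of them suffices.

Assume (b) for $j-1$. By Bertini, a general hyperplane $h=0$ cuts an almost transverse $j$-section in a transverse $(j-1)$-section. Apply Lemma 4.1 to $W$ and $W^2$. The $W_a$ are split, and
$$(W^2)_{2a}\supset (W_a)^2,\qquad (W^2)_{2a+1}\supset b(W_a,W_{a+1})\supset\mathsf S_1(W_a)^2.$$
Hence
$$\operatorname{codim}W^2\le\sum_a\Big(2+\frac{\nu}{2a+1}\Big)\operatorname{codim}(W_a)^2.$$
Beyond a fixed value of $a$, each term is at most $\kappa'\operatorname{codim}W_a$. The earlier terms have bounded sum. This proves (a) for $j$.

Taking $\kappa'<\kappa_j$ proves (b) for $j$, except when $\operatorname{codim}W$ is bounded. In that case $\Theta=(W^2)^\perp$ has bounded dimension by (a), and its elements have bounded rank. By Lemma 4.2 they all factor through one subscheme $\Gamma\subset X\cap\Lambda$ of bounded length.

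Take the image of $W$ in $\mathcal E|_\Gamma$, and let $\widetilde W$ be its preimage in the product of the completed stalks on $X\cap\Lambda$. By (3), $\operatorname{codim}\widetilde W\le\operatorname{codim}W$. Since $\Theta$ annihilates $\widetilde W^2$, Lemma 3.2 gives (b). ∎

**Proposition 4.4.** *There is a lattice system balanced up to $d-1$.*

*Proof.* Suppose $A$ is balanced up to $j-1$. Let $|I|=j$ and $X_I\ne\emptyset$. A general $j$-section is transverse and meets $X_I$. Cofinite up-sets $A'_l\subset A_l^I$ define a submodule of finite colength at one intersection point. Apply Proposition 4.3(a) to its sections, for large $m$. This gives
$$|B(A^I)\setminus B(A')|\le\kappa'\sum|A^I_l\setminus A_l'|+C,\qquad\kappa'<\kappa_j.$$
Consequently the quantity
$$|B(A^I)\setminus B(A')|-\kappa_j\sum|A^I_l\setminus A_l'|$$
attains a maximum over such families $A'$. By Lemma 3.1, every maximizer is $\kappa_j$-balanced.

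Within each $I$-class, replace all the $A'_l$ by one that misses the fewest points. This increases neither $B(A')$ nor the number of missing points. So we may take the maximizer constant on $I$-classes.

Replace $A_l$ by $\{\gamma\in A_l:\gamma^I\in A_l'\}$. This is again a lattice system, and its projection to $I$ is $A'$. Its projection to any $I'\not\supset I$ is unchanged, because a coordinate in $I\setminus I'$ can be made arbitrarily large. Treat the sets $I$ in order of size. ∎

Fix such a system from now on.

## 5. Signatures

**Proposition 5.1.** *Let $\varepsilon>0$. For large $m$, every real $\theta\in P_{2m}^*$ satisfies $|\operatorname{sign}\theta b|\le\varepsilon\operatorname{rank}\theta b$ on $M_m$.*

*Proof.* Take a sequence of nonzero forms $B_m=\theta_mb$ of ranks $\rho_m$, with $m\to\infty$. We show that $\operatorname{sign}B_m/\rho_m\to0$ along any free ultrafilter. All limits are taken along it. Call a quantity *negligible* if it is $o(\rho_m)$.

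*Step 1: an approximate module structure.* Choose a real linear form $h$ that is general, in the sense of Lemma 4.1, for all the kernels $W=\ker B_m$. That lemma gives
$$\operatorname{codim}W_a\le C\operatorname{codim}W_{a'}\qquad(m/3\le a'\le a\le m).$$
Averaging over $a'$ gives $\operatorname{codim}W_a=O(\rho_m/m)$ for $a\ge2m/3$. With $k=\lfloor\sqrt m\rfloor$, the image of $h^kM_{m-k}$ in $M_m/W$ thus has negligible codimension. Choose a nondegenerate subspace $V_m\subset h^kM_{m-k}$ of dimension $\rho_m-o(\rho_m)$.

Let $R$ be the coordinate ring of $X\setminus\{h=0\}$. Let $E\subset K^n$ be the module of sections of $\mathcal E$ there. Dividing by powers of $h$ identifies $E$ with the increasing union of the $M_a$. Let
$$\mathcal A=\{T\in\operatorname{End}(K^n):TE\subset E,\ T^*E\subset E\},$$
where $*$ is the adjoint for $b$. Each $T\in\mathcal A$ raises degrees by a bounded amount. So for large $m$ we can define $T_m\in\operatorname{End}V_m$ by $B_m(T_mu,v)=B_m(Tu,v)$.

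The map $T\mapsto T_m$ is linear and unital, and it respects adjoints. It is multiplicative up to negligible rank. Indeed $B_m(TT'u,v)=B_m(T'u,T^*v)$, and $B_m$ has negligible rank on $V_m^\perp$.

Call any sequence of nondegenerate quadratic spaces of dimension at most $\rho_m$, with maps having these properties, an *approximate module*. Put $\sigma(V)=\lim\operatorname{sign}V_m/\rho_m$. It suffices to show that $\sigma$ vanishes on all approximate modules.

*Step 2: Noetherian induction.* Otherwise, choose an ideal $\mathfrak a\subset R$ maximal among those acting with negligible rank on some approximate module $V$ with $\sigma(V)\ne0$. It is a proper ideal. Let $\mathfrak p$ be a minimal prime over it.

The lattices in one class $\chi$ agree at $\mathfrak p$. Hence $\mathcal A_{\mathfrak p}$ contains the product of the algebras $\operatorname{Mat}_{|\chi|}(R_{\mathfrak p})$. By (T), there is $\mu$ such that $\mu$ times each residue form is hyperbolic. So modulo $\mathfrak p$ there is a block diagonal idempotent $e$ of size $\mu n$ with $e+e^*=1$.

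Lift $e$ so that $e+e^*=1$. The iteration $e\mapsto3e^2-2e^3$ preserves this identity and makes $e-e^2$ vanish modulo any prescribed power of $\mathfrak p$. Clearing denominators, we get $g\in R\setminus\mathfrak p$ and $F\in\operatorname{Mat}_\mu(\mathcal A)$ with
$$F+F^*=g,\qquad F^*F,\ FF^*\in\mathfrak a\operatorname{Mat}_\mu(\mathcal A).\tag{4}$$

For $s\ge1$ let $V^{(s)}_m=\operatorname{im}(g^s)_m$. Its orthogonal complement $\ker(g^s)_m$ is invariant up to negligible dimension. Compressing the operators to a complement of its radical gives an approximate module on which $\mathfrak a+(g^s)$ acts negligibly. By maximality, this module has $\sigma=0$. The signatures of any subspace and of its orthogonal complement add up to the total signature. So $\sigma(V)=\sigma(V^{(s)})$.

By (4), the following hold up to negligible dimension. The images of $g^sF$ and $g^sF^*$ are totally isotropic subspaces of $(V^{(s)})^\mu$, and their sum contains $(V^{(s+1)})^\mu$. A sum of two totally isotropic subspaces has signature zero. Therefore
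$$|\sigma(V)|\le\delta_s-\delta_{s+1},\qquad\delta_s=\lim\dim V_m^{(s)}/\rho_m .$$
The sequence $\delta_s$ is nonincreasing and nonnegative. Letting $s\to\infty$ gives $\sigma(V)=0$, a contradiction. ∎

## 6. Proof of Theorem 1

Choose a general real pencil of hyperplane sections $Y_t=\{h_t=0\}$. Each member either is transverse, or fails to be so at exactly one point, which lies on no other member. This is the usual Lefschetz pencil property. It follows from Bertini and from biduality, applied to the closures of the geometric components of the strata.

Let $\Sigma$ be the finite set of these exceptional points for real $t$. By uniqueness, they are real points. We handle them by imposing congruence conditions.

**Lemma 6.1.** *For $x\in\Sigma$ there is $v_x\in\widehat{\mathcal E}_x$ such that $q(v_x)=0$ and $b(v_x,\widehat{\mathcal E}_x)$ has finite colength in $\widehat{\mathcal P}_x$.*

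*Proof.* In the completion, each unit $c_l$ is plus or minus a square. By (T), the two signs occur equally often in each class. So $\widehat{\mathcal E}_x$ is the completion of $\mathcal F\oplus\mathcal F$ with the form $\beta\perp-\beta$. Here $\mathcal F$ is a sum of monomial modules over $\mathbb R[z_1,\dots,z_d]$, and $\beta=\sum f_l^2$.

Let $f$ be a general real linear combination of generators of $\mathcal F$, and put $v_x=(f,f)$. It suffices to show that $\beta(f,\mathcal F)=\mathcal F^2$ at every point $y\ne0$ of $\mathbb C^d$.

Let $y$ lie on a stratum of dimension $e\ge1$. Consider the nonzero functionals $\theta$ on the fibre of $\mathcal F^2$ at $y$ that have rank $\rho$ on the fibre of $\mathcal F$. They have rank $2\rho$ on the fibre of $\mathcal F\oplus\mathcal F$. By Lemmas 2.2 and 3.2, if they exist they form a cone of dimension $\tau$ with
$$1\le\tau\le2\kappa_{d-e}\,\rho<2^{1-e}\rho .$$
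The union of their kernels has codimension at least
$$\rho-\tau+1\ge(2^{e-1}-1)\tau+2>e.$$
So a general $f$ avoids these kernels at all points of the stratum. Nakayama's lemma finishes the proof. ∎

For $x\in\Sigma$, choose $k$ with $\mathfrak m_x^{k-1}\widehat{\mathcal P}_x\subset b(v_x,\widehat{\mathcal E}_x)$. Put $\mathcal E'_x=\mathfrak m_x^k\widehat{\mathcal E}_x$ and $\mathcal P'_x=b(v_x,\mathcal E'_x)$. Then $b(\mathcal E'_x,\mathcal E'_x)\subset\mathfrak m_x\mathcal P'_x$. By Nakayama's lemma,
$$q(u)\in\mathcal P'_x,\qquad b(u,\mathcal E_x')=\mathcal P_x'\qquad\text{for all }u\in v_x+\mathcal E'_x.\tag{5}$$

Trivialize $\mathcal O(1)$ near $\Sigma$. Let $M'\subset M$ and $P'\subset P$ consist of the sections whose germs lie in $\mathcal E'_x$ and $\mathcal P'_x$ for all $x\in\Sigma$. They have bounded codimension in each degree. Let $\mathbb A\subset M_m$ be the affine space of sections congruent to each $v_x$ modulo $\mathcal E'_x$. It is nonempty for large $m$. By (5), $q$ induces quadratic maps
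$$Q_t:\ U_t=\mathbb A/h_tM'_{m-1}\longrightarrow S_t=P'_{2m}/h_tP'_{2m-1}.$$
Multiplication by $h_t$ is injective. So the $U_t$ form an affine bundle and the $S_t$ a vector bundle over $\mathbb P^1_{\mathbb R}$. Let $Z_t$ and $Z_t^\circ$ be as in §2.

**Proposition 6.2.** *For large $m$, the following hold.*

*(i) For general complex $t$, the variety $Z_t^\circ$ is birational to a smooth projective rationally connected variety.*

*(ii) For every real $t$, the set $Z_t^\circ(\mathbb R)$ is nonempty and connected.*

*Proof.* Suppose first that $Y_t$ is transverse. It misses $\Sigma$, so $h_t$ acts bijectively on $M/M'$ and $P/P'$ in large degrees. Thus $Q_t$ is isomorphic to the homogeneous map $(M/h_tM)_m\to(P/h_tP)_{2m}$.

All split subspaces are good by Proposition 4.3(b). Proposition 5.1 with $\varepsilon<1-2\kappa$ gives $p(\theta)>\kappa\rho(\theta)$ for real $\theta$ of positive rank. Both statements are uniform in $t$. Proposition 2.3 gives (i), and gives (ii) for these $t$.

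It remains to treat the finitely many real $t$ for which $Y_t$ contains a point $x\in\Sigma$. We check the hypotheses of Proposition 2.3(a).

*The subspaces $L_0,L_1$ are good.* Let $L$ be one of them. Its direction space is split. The maps $M'/h_tM'\to M/h_tM$ and $P'/h_tP'\to P/h_tP$ have bounded kernel and cokernel in each degree. So Proposition 4.3(a), with $\kappa'<\kappa$, shows that $L$ is good unless its codimension is bounded.

Assume its codimension is bounded. Then $\Theta(L)$ has bounded dimension, and its elements have bounded rank. It contains the functionals used to define $L$. Extending a functional from $P'_{2m}$ to $P_{2m}$ changes its rank by a bounded amount. By Lemma 4.2, every $\theta\in\Theta(L)$ is therefore a sum of local components on one finite subscheme of $Y_t$ of bounded length.

Call an affine subspace $u+W$ *free at $x$* if $W$ is defined by conditions on jets of bounded order at boundedly many points of $Y_t\setminus\{x\}$. Suppose $u+W$ is free at $x$, $\theta\in\Theta(L)$ and $\theta b(u,W)=0$. By (3), $W$ contains sections with any prescribed jet in $\mathcal E'_x$ and zero jets at the other relevant points. By (5), the component of $\theta$ at $x$ is zero.

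Apply this to $U_t$ and $\theta_0$, taking $u\in L_0$. It follows that $L_0$ is free at $x$. If $L=L_1$, apply it next to $L_0$ and $\theta_1$, taking $u\in L_1$. So $L$ is free at $x$ in either case. Finally, apply it to $L$ and an arbitrary $\theta\in\Theta(L)$.

Thus $L$ and $\Theta(L)$ involve only points where $Y_t$ is transverse. Lemma 3.2 shows that $L$ is good, exactly as in Proposition 4.3(b).

*The index condition.* Let $\theta$ be real and critical. Extending it to $P_{2m}$ and using Proposition 5.1 gives $|\operatorname{sign}\theta|\le\varepsilon\rho(\theta)+C$, with $C$ bounded. This implies $p(\theta)>\kappa\rho(\theta)$ unless $\rho(\theta)$ is bounded.

If $\rho(\theta)$ is bounded, we have just seen that $\theta$ has no component at $x$. It then extends to $P_{2m}$ with the same rank and signature, and Proposition 5.1 applies with no additive error. ∎

**End of the proof of Theorem 1.** The union $\mathcal Z^\circ$ of the $Z_t^\circ$ is smooth over $\mathbb P^1_{\mathbb R}$. By (ii), the map $\mathcal Z^\circ(\mathbb R)\to\mathbb P^1(\mathbb R)$ is a submersion onto a circle with connected fibres. It has a $C^\infty$ section: cover the circle by finitely many local sections, and join consecutive ones using paths in the fibres.

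Embed $\mathcal Z^\circ$ as a dense open set in a smooth projective $\mathfrak X\to\mathbb P^1_{\mathbb R}$. By (i), the general fibre is rationally connected. Theorem 2 gives an algebraic section that meets $\mathcal Z^\circ$. This is a vector $u\in(M/h_tM)_m$ over $\mathbb R(t)$ with $Q_t(u)=0$ and $dQ_t$ onto at $u$.

The generic member of the pencil has function field $K$. Evaluating $u$ at its generic point gives a vector in $K^n$ on which $q$ vanishes. This vector is nonzero, because $b(u,M_m)$ fills $(P/h_tP)_{2m}$, whose evaluation is nonzero. So $q$ is isotropic, and $u(K)\le2^d$.

For the lower bound, take a closed point with residue field $\mathbb C$ on a smooth model of $K$. Choose local parameters $z_1,\dots,z_d$ with $z_1=1+f^2$, where $f$ takes the value $\sqrt{-1}$ there. The form $\bigotimes_k\langle1,-z_k\rangle$ is torsion, since $z_1$ is a sum of squares. It is anisotropic over $\mathbb C((z_1))\cdots((z_d))$, and so over $K$. ∎

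## 7. A proof of Theorem 2

The idea of grafting many rational curves onto a smooth map is due to Gournay [Go], following Taubes and Donaldson. See [DGX] and [Wu] for the general complex and real approximation theorems.

By [BW, Proposition 2.3], we may assume that the given section extends to a conjugation-equivariant holomorphic section near $\mathbb P^1(\mathbb R)$. Local holomorphic sections exist near the nonreal critical values of $f$ by [GHS]. Smooth rationally connected varieties are simply connected. So these sections extend to an equivariant $C^\infty$ section $s$ over $\mathbb P^1(\mathbb C)$ that is holomorphic near the real circle and near the critical values. Everything below is done equivariantly.

Identify a neighbourhood of $s$ with a neighbourhood of zero in $s^*T_f$, smoothly in the base and holomorphically on the fibres. If a small section $\zeta$ corresponds to the section $g$ of $f$, then
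$$\bar\partial g=\eta+D\zeta+\mathcal N(\zeta).$$
Here $\eta=\bar\partial s$, $D$ is a Cauchy–Riemann operator, and $|\mathcal N(\zeta)|\le C|\zeta|^2$.

By unique continuation for the adjoint operator, the image of $D$ has a finite-dimensional complement $\mathcal H$ of smooth forms supported away from the circle and the critical values. Choose a bounded right inverse
$$G:L^4\to W^{1,4}\times\mathcal H$$
of $(\zeta,\varphi)\mapsto D\zeta+\varphi$. It is compact as a map into $C^{1/4}\times\mathcal H$. The supports of $\eta$ and of $\mathcal H$ lie in a compact set $\Omega$ avoiding the circle and the critical values.

There are very free rational curves through every point of a smooth fibre [Ko, IV.3.9]. Deforming them gives, near each point of $s(\Omega)$, holomorphic maps $\Phi_k(y,\tau)$ with $\tau\in\mathbb P^1$ and the following properties:

- $\Phi_k(y,0)=y$ and $f\Phi_k(y,\tau)=f(y)$;
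- the fields $V_k=\partial_\tau\Phi_k(\cdot,0)$ form a frame of $T_f$.

Finitely many such neighbourhoods cover $s(\Omega)$.

Let $\mathcal B=\{\|\zeta\|_{C^{1/4}}\le\varepsilon,\ \|\varphi\|\le\varepsilon\}$, with $\varepsilon$ small. Cover the upper half of $\Omega$ by grid squares of side $\delta$. In each square fix one family $(\Phi_k)$ and disjoint discs of radius comparable to $\delta$, with centres $w_k$. Let $\psi_k$ be a rescaled fixed cutoff, supported in the $k$-th disc and equal to 1 near $w_k$. Given $(\zeta,\varphi)\in\mathcal B$, replace $g$ on that disc by
$$\Phi_k\Big(g(w),\ \frac{\lambda_k\delta^2\psi_k(w)}{w-w_k}\Big),$$
and make the conjugate change in the lower half-plane. The constants $\lambda_k$ are determined by requiring
$$-\pi\sum_k\lambda_kV_k(g)\,d\bar w=\varphi-\eta$$
at the centre of the square. They are uniformly bounded and depend continuously on $(\zeta,\varphi)$.

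Write $\tau$ for the second argument of $\Phi_k$. The modified section is holomorphic provided $\bar\partial g+\xi=0$, where
$$\xi=(\partial_y\Phi_k)^{-1}\partial_\tau\Phi_k\cdot\bar\partial\tau$$
on the annuli where $d\psi_k\ne0$, and $\xi=0$ elsewhere. On these annuli $\tau=O(\delta)$ and $\bar\partial\tau=O(1)$. Moreover
$$\int\frac{\partial_{\bar w}\psi_k}{w-w_k}\,dA=-\pi .$$
Hence $\omega=\xi+\eta-\varphi$ is uniformly bounded and has mean $O(\delta^{1/4})$ on each square. So $\omega\to0$ weakly in $L^4$ as $\delta\to0$, uniformly on $\mathcal B$. By compactness of $G$, we get $G\omega\to0$ in $C^{1/4}\times\mathcal H$, again uniformly.

For small $\varepsilon$ and then small $\delta$, the compact continuous map
$$(\zeta,\varphi)\mapsto-G(\mathcal N(\zeta)+\omega)$$
therefore preserves $\mathcal B$. It has a fixed point by Schauder's theorem, and at that point $\bar\partial g+\xi=0$. The modified section is holomorphic and equivariant, hence algebraic over $\mathbb R$. On the real circle it is within $O(\varepsilon)$ of $s$. ∎
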